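\documentclass[12pt, reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumerate, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bF}{\mathbf F}
\newcommand{\bm}{\mathbf m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\pD}[1]{{}^pD^{\le #1}}
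\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}
\title[Frobenius orbits of random systems]{Frobenius orbits on the solutions of a random polynomial system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take $n$ random equations of degree $d$ on a smooth projective variety of dimension $n$ over $\F_q$. Frobenius permutes their $N$ solutions. For fixed $q$ and growing $d$, Poonen's sieve describes the very short cycles of this permutation, but almost every solution lies in a long one. We determine the law of the long cycles. If $q$ is large in terms of $u$ and the ambient dimension, then the cycle lengths exceeding $N/u$ have the same distribution as in a uniformly random permutation, up to an error in total variation that tends to zero with $1/d$. This gives Dickman's law for polynomial systems over a fixed field, and the Poisson--Dirichlet law when $q$ tends to infinity after $d$. The main step is an asymptotic formula for divisor sums over a linear system on a curve whose genus is too large for the Riemann hypothesis to be of use.
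\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random systems over a finite field}

Let $X \subset \PP^M$ be a smooth, projective, geometrically connected variety of dimension $n \ge 2$ over $\F_q$, for instance $X = \PP^n$. Choose forms $F_1, \ldots, F_n$ of degree $d$ over $\F_q$ independently and uniformly, and put
\[
X_\bF = X \cap \{F_1 = \cdots = F_n = 0\}, \qquad N = d^n \deg X.
\]
With probability tending to $1$ as $d \to \infty$, this is a finite scheme of length $N$. The degrees of its closed points are the cycle lengths of Frobenius on the solutions. For one polynomial in one variable they would be the degrees of the irreducible factors, which are well known to behave like the cycle lengths of a random permutation \cite{ABT1993}.

\begin{problem}\label{problem}
With $q$ fixed and $d \to \infty$, are the long cycles of Frobenius on $X_\bF$ distributed like those of a uniformly random element of the symmetric group $\fS_N$?
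\end{problem}

For $u \ge 1$, let $\cL_u(\bF)$ be the multiset of those degrees of closed points of $X_\bF$ that exceed $N/u$, taken to be empty if $X_\bF$ is infinite. For a uniformly random $\sigma \in \fS_N$, let $\cL_u(\sigma)$ be the multiset of its cycle lengths that exceed $N/u$.

\begin{thm}\label{main}
There is a constant $q_0(M,u) = \exp(O_M(u \log 2u))$ such that, for each fixed $q \ge q_0(M,u)$ and each $X$ as above,
\[
\sum_{\nu} \bigl| \Prob(\cL_u(\bF) = \nu) - \Prob(\cL_u(\sigma) = \nu) \bigr| \longrightarrow 0 \qquad (d \to \infty).
\]
\end{thm}

The characteristic is arbitrary, and $q$ may be prime. Combining the theorem with the classical limit laws for permutations \cite{ABT2003} gives the following.

\begin{cor}\label{Dickman}
\begin{enumerate}[(i)]
\item For $q \ge q_0(M,u)$, the probability that every closed point of $X_\bF$ has degree at most $N/u$ tends to the Dickman function $\rho(u)$ as $d \to \infty$.
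\item Let $X = \PP^n$, and list the degrees of the closed points of $X_\bF$ in decreasing order, divided by $N$. If first $d \to \infty$ and then $q \to \infty$, this sequence converges in law to the Poisson--Dirichlet distribution with parameter $1$.
\end{enumerate}
\end{cor}

In (ii), the inner limit is understood as a limit superior of the distance between the two laws. We stress that $q_0$ depends on $u$. For a single field we obtain the exact limit law above the scale $N/u$, but we do not prove the full Poisson--Dirichlet law.

\subsection{Divisor sums on a curve}

We condition on $F_1, \ldots, F_{n-1}$, which cut out a scheme $C_0 \subset X$. When $C_0$ is a reduced curve, let $C$ be its normalisation and let $\delta = \dim_{\F_q} \mathcal O_C / \mathcal O_{C_0}$.

\begin{defn}\label{good}
Let $B \ge 1$. We say that $C_0$ is \emph{$B$-good} if it is a geometrically integral curve with
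\[
\delta \le B, \qquad \sum_{m \ge 1} \bigl| \#C(\F_{q^m}) - q^m \bigr| \, q^{-3m/4} \le B.
\]
\end{defn}

We will see that this is very likely when $B$ is large. Assume it, and let $V_e \subset H^0(C, \mathcal O(e))$ be the image of the space of forms of degree $e$. For a function $f$ on the effective divisors of $C$, write $\langle f \rangle$ for the mean of $f(\dv F)$ over $0 \ne F \in V_d$. Let $1_a$ and $\mu_a$ be the functions that agree with $1$ and with the M\"obius function in degree $a$, and vanish in other degrees. We study the Dirichlet convolutions
\begin{equation}\label{f}
f = f_1 * \cdots * f_k, \qquad f_i \in \{1_{a_i}, \mu_{a_i}\}, \qquad a_1 + \cdots + a_k = N.
\end{equation}
Put
\begin{equation}\label{params}
c = \tfrac12 (10M)^{-M}, \qquad j = \Bigl\lfloor \frac{c^2 N}{10k} \Bigr\rfloor,
\end{equation}
and call the factor $f_i$ \emph{long} if $a_i \ge 5j/c$. Finally, let $\lambda(A)$ be the length of the scheme-theoretic image in $\PP^M$ of an effective divisor $A$. Thus $\deg A - \delta \le \lambda(A) \le \deg A$.

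Theorem \ref{main} follows from the next two results. In both, $k \ge 2$ is fixed, $C_0$ is $B$-good, $f$ is as in \eqref{f}, and $q \ge q_1(M,k)$ for a suitable $q_1(M,k) = \exp(O_M(k \log k))$.

\begin{thm}\label{short}
If $f_k = 1_{a_k}$ and $a_1 + \cdots + a_{k-1} \le cN/2$, then
\[
\langle f \rangle = \sum_A (f_1 * \cdots * f_{k-1})(A) \, q^{-\lambda(A)} + O(q^{-d/3}).
\]
\end{thm}

\begin{thm}\label{long}
\begin{enumerate}[(i)]
\item If $f_1 = \mu_{a_1}$ is long, then $\langle f \rangle \ll 2^{-N}$.
\item If $f_1 = 1_{a_1}$ and $f_2 = 1_{a_2}$ are both long, then
\[
\langle f \rangle = \langle 1_{a_1 - j} * 1_{a_2 + j} * f_3 * \cdots * f_k \rangle + O(2^{-N}).
\]
\end{enumerate}
\end{thm}

\subsection{History}

When $d$ is fixed and $q \to \infty$, the question is one of monodromy. Entin \cite{Ent2021} proved that in this regime the Frobenius class of an intersection of $n$ hypersurfaces in $\PP^n$ equidistributes in $\fS_N$, with an error $O_{n,d}(q^{-1/2})$. Jain \cite{Jai2024} found the distribution of the number of rational solutions.

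For fixed $q$, the basic tool is the closed point sieve of Poonen \cite{Poo2004}, extended to complete intersections by Bucur and Kedlaya \cite{BK2012}; see also Bertucci and Howe \cite{BH2025}. It treats closed points as independent while their total degree is at most about $d$. Problem \ref{problem} concerns points whose degree has order $d^n$.

One can also detect a complete linear system on $C$ by characters of the class group and apply Weil's theorem. If $g$ is the genus, the relative error is then roughly $q^{g - N/2}$. Since $2g \sim (n-1)N$, this just succeeds for $X = \PP^2$ and gives nothing for $n \ge 3$.

For polynomials in one variable over a large fixed field, the limits of the Riemann hypothesis have been passed by cohomological methods, notably by Sawin \cite{Saw2021}, Sawin and Shusterman \cite{SS2022}, and Gou, Wang and Xu \cite{GWX2026}. The curve in those works is $\PP^1$. We know of no earlier result on the law of the long cycles in Problem \ref{problem} for $n \ge 3$.

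\subsection{Methods}

A hyperplane section of $C$ has only $N/d$ points, and for $n \ge 3$ they already fail to impose independent conditions on $V_d$. Both parts of the proof must cope with such dependent sets. For Theorem \ref{short} we compare degree $d$ with degree $d/2$. Hilbert functions increase strictly until they stabilise, so dependent sets are very rare.

For Theorem \ref{long} we show that the top cohomology of the variety of factorisations $\dv F = A_1 + \cdots + A_k$ vanishes with suitable coefficients. Artin's theorem lets us impose $j$ generic double points on $A_1$, and we then show that one of them kills the local cohomology. In part (i) the coefficients are a sign sheaf. That a double zero kills cohomology with sign coefficients is also the mechanism in Anderson et al.\ \cite[\S 5]{ACD2026}; we need it only in a local form. In part (ii) there is a main term. We remove it using a complex that plays the role of the Ramanujan sum $1 - q^j 1_{\Xi \le A_1}$, for a prime $\Xi$ of degree $j$. The vanishing then says that $\Xi$ divides $A_1$ with the expected frequency, so we may move $\Xi$ from $A_1$ to $A_2$.

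A given double point need not deform independently of the other singularities of $\dv F$. Lemma \ref{costalk} overcomes this by passing to a proper cover on which one of the $j$ points always does.

\subsection*{Notation}

We assume throughout that $d$ is large. Unless indicated otherwise, implied constants and the meaning of `large' may depend on $X$, $q$, $B$, $k$ and $u$. Sheaves have coefficients in $\Ql$, where $\ell$ differs from the characteristic $p$. We write $\Sym^a$ for $\Sym^a C$, and $\pD{w}$ for the complexes $K$ with $i + \dim \operatorname{supp} \cH^i K \le w$ for all $i$.

\subsection*{Organisation}

Section \ref{curves} collects facts about $C$, and \S\ref{deduction} deduces Theorem \ref{main} from Theorems \ref{short} and \ref{long}. We prove Theorem \ref{short} in \S\ref{shortsec}. Section \ref{Betti} bounds Betti numbers, and \S\ref{longsec} proves Theorem \ref{long}.

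\section{Good curves and their Hilbert functions}\label{curves}

We use the following case of \cite[Theorem 1.2]{BK2012}. For fixed $b$, the probability that $C_0$ and $X_\bF$ are both smooth of the expected dimension away from the closed points of degree at most $b$ is at least $1 - O(q^{-b}) - o(1)$.

\begin{lemma}\label{mostgood}
Given $\varepsilon > 0$, there is a $B$ such that $C_0$ is $B$-good with probability at least $1 - \varepsilon$ for all large $d$.
\end{lemma}

\begin{proof}
We first bound $\delta$. It suffices to do so at each of finitely many closed points $x$. Let $R = \F_q(x)[[z_1, \ldots, z_n]]$ be the completed local ring of $X$ at $x$, with maximal ideal $\mathfrak m$. For Haar-random $\phi_1, \ldots, \phi_{n-1} \in R$, let $\mathfrak a$ be the ideal generated by the $\phi_i$ and the maximal minors of their Jacobian matrix. We claim that $\mathfrak a$ almost surely contains a power of $\mathfrak m$.

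Following Poonen, replace $\phi_i$ by $\phi_i + \sum_t g_{it}^p z_t + h_i^p$ with independent Haar-random $g_{it}$ and $h_i$, which preserves the law. Reveal the partial derivatives one at a time, and then the values. Conditionally on its predecessors, each of these $n^2 - 1$ elements lies in a given coset of a given prime $\mathfrak p \ne \mathfrak m$ with probability zero, because $\mathfrak p$ has infinite index. The locus of singular $1$-jets in $(\operatorname{Spec} R \setminus \{\mathfrak m\}) \times \mathbb A^{n^2-1}$ has codimension $n+1$, so it has dimension $n^2 - 3$. Equating the coordinates to the revealed elements almost surely lowers this dimension at every step, which proves the claim.

By Nakayama's lemma, the condition $\mathfrak m^t \subset \mathfrak a$ depends on a finite jet, and finite jets of the $F_i$ are uniform for large $d$. The Jacobian ideal of a reduced curve lies in the conductor \cite{LS1981}, whose colength is $\delta$ because $C_0$ is Gorenstein. So, outside an event of probability $\varepsilon/2$, the scheme $C_0$ is a reduced curve with $\delta \le B_1$, for some $B_1$ independent of $d$.

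For closed points $x$ of degree at most $d/2$, the events $x \in C_0$ are pairwise independent, with probability $q^{-(n-1)\deg x}$. By the Lang--Weil estimate, for $m \le d/2$ the number $\#C_0(\F_{q^m})$ has mean $q^m + O(q^{m/2})$ and variance $O(mq^m)$. Hence
\[
\sum_{m \le d/2} \bigl| \#C_0(\F_{q^m}) - q^m \bigr| \, q^{-3m/4}
\]
has bounded expectation, and is bounded outside an event of probability $\varepsilon/2$.

Now $C_0$ is geometrically connected, by Grothendieck's connectedness theorem, so it has at most $B_1 + 1$ geometric components. Its arithmetic genus is $\frac{n-1}{2} N + O(d^{n-1})$ by adjunction. Applying Weil's bound with some $m \in [d/4, d/2]$ divisible by $(B_1+1)!$, we see that there is only one component. The point counts of $C$ and $C_0$ differ by $O(B_1)$, and Weil's bound disposes of the terms with $m > d/2$.
\end{proof}

From now on $C_0$ is $B$-good, so $g \le MN$. Let $\zeta(z)$ be the zeta function of $C$. By Definition \ref{good}, the function $(1-qz)\zeta(z)$ and its reciprocal are holomorphic and bounded on $|z| \le q^{-3/4}$. Let $\varkappa \asymp 1$ be its value at $1/q$, and let $\Lambda$ be the von Mangoldt function. Then
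\begin{equation}\label{zeta}
\sum_{\deg A = a} 1 = \varkappa q^a + O(q^{3a/4}), \quad
\sum_{\deg A = a} \mu(A) \ll q^{3a/4}, \quad
\sum_{\deg A = a} \Lambda(A) = q^a + O(q^{3a/4}).
\end{equation}

For an effective divisor $A$ over any extension of $\F_q$, let $V_e(-A)$ be the subspace of $V_e$ vanishing on $A$, and let $h_A(e)$ be its codimension. This is the Hilbert function of the image of $A$ in $\PP^M$. We recall two standard facts about a finite subscheme of $\PP^M$; see \cite[Chapter 4]{Eis2005}. Its Hilbert function increases strictly until it reaches the length. If it has reached the length in degree $e$, then the subscheme is cut out by forms of degree $e+1$.

\begin{lemma}\label{rank}
Let $e \ge d/10$, and suppose that $A \le \dv F$ for some non-zero $F \in V_d$, over any extension of $\F_q$. Then
\[
h_A(e) \ge 2c(\deg A - \delta).
\]
In particular $\dim V_e \ge cN$, and $h_A(e) \ge c \deg A$ whenever $\deg A \ge 2\delta$.
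\end{lemma}

\begin{proof}
The finite scheme $C_0 \cap \{F = 0\}$ is cut out by forms of degree $d$, so it lies in a finite complete intersection of $M$ such forms. The latter imposes independent conditions in degree $Md$, and so does each of its subschemes. Thus $h_A(Md) = \lambda(A)$.

We use Macaulay's observation that $h_A(e)/\binom{e+M}{M}$ is non-increasing. Indeed, this is the proportion of monomials of degree $e$ outside an initial ideal, and deleting a uniformly chosen factor from a uniform monomial of degree $e+1$ gives a uniform monomial of degree $e$. Hence $h_A(e) \ge (e/Md)^M \lambda(A)$ for $e \le Md$. For the bound on $\dim V_e$, take $A = \dv F$.
\end{proof}

\section{A model, and deduction of Theorem \ref{main}}\label{deduction}

We compare $\dv F$ with a random effective divisor of degree $N$, weighted to account for the singularities of $C_0$. Let $R$ be the product of the completed local rings of $C_0$ at its singular points. It has index $q^\delta$ in its normalisation $\widetilde R$. Let $\fc$ be the conductor, regarded as a divisor of degree $2\delta$ on $C$. If $h \in \widetilde R$ is Haar-random, then $\dv h$ is an effective divisor supported on $\fc$. Define
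\[
w(D) = q^\delta \Prob(h \in R \mid \dv h = D'), \qquad \theta(E) = \Prob(\min(\dv h, \fc) = E),
\]
where $D'$ is the part of $D$ supported on $\fc$. The weight $w$ is bounded, and it equals $1$ if $C_0$ is smooth. It depends only on $\min(D, \fc)$, since $R$ contains the conductor ideal. Moreover,
\begin{equation}\label{widentity}
q^{-\deg A} \sum_{E \le \fc} \theta(E) w(A+E) = q^{-\lambda(A)}.
\end{equation}
It suffices to check this for $A$ supported on $\fc$, when both sides are $q^\delta \Prob(h \in R,\ \dv h \ge A)$. Put
\[
\cM(f) = \frac{1}{\varkappa q^N} \sum_{\deg D = N} w(D) f(D).
\]

\begin{prop}\label{model}
If $q \ge q_1(M,k)$, then $\langle f \rangle = \cM(f) + O(q^{-d/3})$ for every $f$ as in \eqref{f}.
\end{prop}

\begin{proof}[Proof assuming Theorems \ref{short} and \ref{long}]
Prescribing $\min(A_1, \fc)$ alters boundedly many Euler factors in the proof of \eqref{zeta}. So, uniformly in $A$,
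\begin{align*}
\sum_{\deg A_1 = a} w(A + A_1) &= \varkappa q^a \sum_{E \le \fc} \theta(E) w(A+E) + O(q^{3a/4}), \\
\sum_{\deg A_1 = a} \mu(A_1) w(A+A_1) &\ll q^{3a/4}.
\end{align*}
Together with \eqref{widentity}, these show that Theorems \ref{short} and \ref{long} also hold with $\cM(\cdot)$ in place of $\langle \cdot \rangle$, with errors $O(q^{-j/4})$.

If $f$ has a long M\"obius factor, then both $\langle f \rangle$ and $\cM(f)$ are negligible. Otherwise the factor of largest degree, which is long, has the form $1_a$, and we may take it to be $f_k$. While another factor is long, we use Theorem \ref{long}(ii) to transfer degree $j$ from it to $f_k$. After $O(1)$ transfers the other factors have total degree at most $5jk/c \le cN/2$, and Theorem \ref{short} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $q \ge q_1(M,k)$ for all $2 \le k \le 2u+1$. Let $\bm = (m_1, \ldots, m_t)$ range over tuples of integers exceeding $N/u$ with $s = N - \sum m_i \ge 0$, so that $t < u$. Let $\Lambda_m = \sum_b b \, \mu_{m-b} * 1_b$ be the restriction of $\Lambda$ to degree $m$, and put
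\[
p_\bm = \frac{1}{m_1 \cdots m_t}, \qquad \Phi_\bm = p_\bm \, \Lambda_{m_1} * \cdots * \Lambda_{m_t} * 1_s.
\]
Only $O(1)$ prime powers of a given degree meet $\fc$. Hence Proposition \ref{model}, \eqref{zeta} and the case $A = 0$ of \eqref{widentity} give
\[
\langle \Phi_\bm \rangle = p_\bm \bigl( 1 + O(q^{-s/4}) + o(1) \bigr).
\]
Therefore, uniformly over $B$-good curves,
\begin{equation}\label{correlations}
\sum_\bm \bigl| \langle \Phi_\bm \rangle - p_\bm \bigr| = o(1).
\end{equation}
Since $\sum_{A \le D} \Lambda(A) = N$ when $\deg D = N$, we also have
\begin{equation}\label{bounded}
\sum_\bm \Phi_\bm(D) \ll_u 1, \qquad \sum_\bm p_\bm \ll_u 1.
\end{equation}

Let $\varepsilon > 0$ and $D = \dv F_n$. Let $\cE$ be the event that $C_0$ is $B$-good, that $C_0$ and $X_\bF$ are smooth of the expected dimension away from points of degree at most $B$, and that $D$ has multiplicity at most $B'$ at each prime above those points. There are boundedly many such primes $P$, and $vP \le D$ has probability at most $q^{\delta - v}$ for fixed $v$. By \S\ref{curves}, we can thus choose $B$ and $B'$ so that $\Prob(\cE) \ge 1 - \varepsilon$.

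On $\cE$, the value $\Phi_\bm(D)$ counts ordered tuples of distinct closed points of $X_\bF$ with degrees $m_1, \ldots, m_t$. Inclusion--exclusion then gives
\[
1_{\cL_u(\bF) = \nu} = \frac{1}{\# \operatorname{Aut} \nu} \sum_{t \ge 0} \frac{(-1)^t}{t!} \sum_{\bm' = (m_1', \ldots, m_t')} \Phi_{(\nu, \bm')}(D).
\]
The same identity holds for the cycles of $\sigma$, and the expected number of ordered tuples of distinct cycles with lengths $\bm$ is exactly $p_\bm$. Each tuple occurs for $O_u(1)$ multisets $\nu$. By \eqref{correlations} and \eqref{bounded}, the sum in the theorem is $O_u(\varepsilon) + o(1)$.
\end{proof}

\section{Proof of Theorem \ref{short}}\label{shortsec}

Put $e = \lfloor d/2 \rfloor$ and $e' = \lfloor d/4 \rfloor$. Let $\Omega(G)$ be the number of primes of $\dv G$, counted with multiplicity. As in the divisor bounds of Erd\H os and Shiu \cite{Shi1980}, we control $\Omega(G)$ through the smallest prime factors.

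\begin{lemma}\label{Shiu}
Let $y = k^{1/c^2}$. If $q \ge 4y$, then the mean of $k^{\Omega(G)}$ over $0 \ne G \in V_e$ is $N^{O(1)}$.
\end{lemma}

\begin{proof}
Fix a total order on the primes of $C$ refining the order by degree. List the primes of $\dv G$ as $P_1 \le P_2 \le \cdots$, with multiplicity, and put $D_i = P_1 + \cdots + P_i$. Let $t$ be maximal with $\deg D_t \le cN/2$. Since $\deg \dv G \le N$, we have $\Omega(G) \le 2(t+1)/c$.

Call an index $i \le t$ \emph{active} if $V_{e'}(-D_i) \ne V_{e'}(-D_{i-1})$, and let $Q_1 \le \cdots \le Q_s$ be the primes with active indices. For each $x \ge 1$, Lemma \ref{rank} gives
\[
\sum_{\deg Q_i \le x} \deg Q_i \ge 2c \Bigl( \sum_{i \le t,\ \deg P_i \le x} \deg P_i - \delta \Bigr).
\]
Integrating against $x^{-2} \, dx$ over $[1, \infty)$ yields $s \ge 2c(t - \delta)$. Hence $k^{\Omega(G)} \ll y^s$.

The sequence $(Q_i)$ alone determines divisors $A_i$, as follows. Put $A_0 = 0$ and $U_i = V_{e'}(-A_i)$. Let $b_i$ be the least order of vanishing at $Q_i$ of an element of $U_{i-1}$, and put $A_i = \max(A_{i-1}, (b_i+1)Q_i)$. If $i^*$ is the $i$th active index, then induction shows that $b_i$ is the multiplicity of $Q_i$ in $D_{i^*-1}$, that $A_i \le D_{i^*}$, and that $U_i = V_{e'}(-D_{i^*})$. In particular, $G \in V_e(-A_s)$ and $\dim U_i \ge cN/2$.

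We now bound the index of $V_e(-A_i)$ in $V_e(-A_{i-1})$. Fix $Q_1, \ldots, Q_{i-1}$, and let $Q = Q_i$ vary. Let $W_m(Q)$ be the space of coefficients of order $b_i$ at $Q$ of the elements of $U_{i-1} V_m$. After dehomogenising, this is a non-zero subspace of the residue field of $Q$. The index is at least $\#W_{e-e'}(Q)$.

If $Q$ lies over a smooth point of $C_0$, then the affine coordinates generate its residue field, so the spaces $W_m(Q)$ grow strictly until they fill that field. The reciprocal of the index is then at most $\alpha(Q) + \beta(Q)$, where
\[
\alpha(Q) = q^{-\deg Q}, \qquad \beta(Q) = q^{-(e-e')} / \#W_0(Q).
\]
For the $O(1)$ remaining primes, the same holds with $\alpha(Q) = 1/q$ and $\beta(Q) = 0$.

Now $1/\#W_0(Q)$ is at most the probability that a uniform element of $U_{i-1}$ vanishes at $Q$. A non-zero element vanishes at no more than $N$ primes, and there are $O(q^{cN/2})$ possible primes $Q$. Therefore
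\[
\sum_Q \beta(Q) \le \beta_0 := 2N q^{-(e-e')}.
\]

Expand the product of the factors $\alpha + \beta$, and suppose that $\beta$ is chosen at $v$ places. Fix the primes at the other places, which form a non-decreasing sequence, and sum over the $v$ remaining primes from last to first. Writing $H_m$ for the complete symmetric polynomial of degree $m$ in the numbers $\alpha(Q)$ with $\deg Q \le N$, we obtain
\[
\E \, y^s \ll \sum_{v \le s} \binom{s}{v} y^s \beta_0^v H_{s-v}
\le \sum_{v \ge 0} (2y\beta_0)^v \prod_{\deg Q \le N} \bigl( 1 - 2y\alpha(Q) \bigr)^{-1}.
\]
This is $N^{O(1)}$, since $2y\alpha(Q) \le 1/2$ and $\sum_{\deg Q \le N} \alpha(Q) \le \log N + O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
A non-zero $F \in V_d$ vanishes on $A$ with probability $q^{-h_A(d)} + O(q^{-cN})$. Let $\tau_k$ denote the $k$-fold divisor function. By \eqref{zeta},
\begin{equation}\label{trivial}
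\sum_{\deg A \le cN/2} \tau_{k-1}(A) \ll N^k q^{cN/2},
\end{equation}
so the terms $O(q^{-cN})$ are negligible. If $h_A(d) \ne \lambda(A)$, then $h_A(d) \ge h_A(e) + d - e$. The error made in replacing $h_A(d)$ by $\lambda(A)$ is thus at most
\[
q^{-(d-e)} \sum_{\deg A \le cN/2} \tau_{k-1}(A) q^{-h_A(e)}
= \frac{q^{-(d-e)}}{\#V_e} \sum_{G \in V_e} \ \sum_{\substack{\deg A \le cN/2 \\ G \in V_e(-A)}} \tau_{k-1}(A).
\]
The inner sum is bounded by \eqref{trivial} if $G = 0$, and by $\tau_k(\dv G) \le k^{\Omega(G)}$ otherwise. By Lemma \ref{Shiu}, the error is at most $q^{-d/2} N^{O(1)}$.
\end{proof}

\section{Betti numbers on a linear system}\label{Betti}

For a representation $\pi$ of $\fS_N$, put $\cF_\pi = (\varpi_* \Ql \otimes \pi)^{\fS_N}$, where $\varpi \colon C^N \to \Sym^N$ is the quotient map. In this section $C$ is any smooth, projective, connected curve of genus $g$ over $\overline\F_q$.

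\begin{prop}\label{BettiProp}
For every linear system $\Pi \subset \Sym^N$, complete or not,
\[
\sum_i \dim H^i(\Pi, \cF_\pi) \le 2^{9(N+g+1)} \dim \pi.
\]
\end{prop}

We compare $\Pi$ with a general linear system in characteristic zero. For a perverse sheaf $K$ on $\PP^r$, put
\[
x(K) = \max_{0 \le i \le r} |\chi(L_i, K)|, \qquad b(K) = \max_{0 \le i \le r} \sum_m \dim H^m(L_i, K),
\]
where $L_i$ is a general $i$-plane. The first part of the next lemma is the weak Lefschetz argument used by Katz \cite{Kat2001}.

\begin{lemma}\label{subquotient}
We have $x(K) \le b(K) \le 4^{r+1} x(K)$. Over $\overline\F_q$, every perverse subquotient $K'$ of $K$ satisfies $x(K') \le 4^{r+1} x(K)$.
\end{lemma}

\begin{proof}
The complex $K_i = K|_{L_i}[i-r]$ is perverse. Let $b_i$ be its total Betti number. By weak Lefschetz, its cohomology in negative degrees has dimension at most $b_{i-1}$, and by duality the same holds in positive degrees. Hence $b_i \le x(K) + 4b_{i-1}$, which gives the first claim.

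Let $T_i$ be the complement of $i+1$ general hyperplanes in $L_i$. This is a torus, and perverse sheaves on a torus have non-negative Euler characteristic \cite[Corollaire 3.4.4]{GL1996}. So $0 \le \chi_c(T_i, K_i') \le \chi_c(T_i, K_i)$, and the last number is at most $2^{r+1} x(K)$ by inclusion--exclusion. Finally, $L_i$ is a disjoint union of fewer than $2^{r+1}$ such tori.
\end{proof}

\begin{lemma}\label{charzero}
For a curve of genus $g$ in characteristic zero and $N \ge 2g-1$, let $L$ be a general $i$-plane in a general fibre of $\Sym^N \to \Pic^N$. Then
\[
|\chi(L, \cF_\pi)| \le 2^{2N+3g+2} \dim \pi.
\]
\end{lemma}

\begin{proof}
By the Lefschetz formula, $|\chi(L, \cF_\pi)| / \dim \pi$ is at most the mean of $|\chi(W_\sigma)|$ over $\sigma \in \fS_N$, where $W_\sigma$ is the fixed locus of $\sigma$ in $\varpi^{-1}(L)$. If $\sigma$ has cycle lengths $m_1, \ldots, m_s$, then $W_\sigma$ is the preimage of $L$ under the map $C^s \to \Sym^N$ given by $(y_a) \mapsto \sum m_a y_a$. Put $t = N - g - i$. By generic smoothness and Bertini's theorem, $W_\sigma$ is a transverse intersection of $t$ divisors in a smooth fibre of $C^s \to \Pic^N$.

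Let $\Theta$ be the class of that fibre, let $\eta_a$ be the class of a point in the $a$th factor, and let $\xi = \sum m_a \eta_a$. Then
\[
\chi(W_\sigma) = \int_{C^s} \Theta \, \frac{\xi^t}{(1+\xi)^t} \prod_a \bigl( 1 + (2-2g)\eta_a \bigr).
\]
We have $\eta_a^2 = 0$. For $\#J = g$ we also have $\int \Theta \prod_{a \notin J} \eta_a = g! \prod_{a \in J} m_a^2$, as in de Jonqui\`eres' formula \cite[Chapter VIII, \S 5]{ACGH}. Consequently
\[
|\chi(W_\sigma)| \le \sum_{v \le i} \Bigl| \binom{-t}{v} \Bigr| \sum_{I,J} (2g+2)^{s-t-v-g} \, (t+v)! \prod_{a \in I} m_a \cdot g! \prod_{a \in J} m_a^2,
\]
where $I$ and $J$ are disjoint sets of cycles of sizes $t+v$ and $g$. By the cycle index formula, the mean over $\sigma$ of the inner sum is the coefficient of $z^N$ in
\[
(1-z)^{-2g-2} \Bigl( \frac{z}{1-z} \Bigr)^{t+v} \Bigl( \frac{z}{(1-z)^2} \Bigr)^g.
\]
Evaluating at $z = 1/2$ bounds this coefficient by $2^{N+3g+2}$. The binomial coefficients sum to $\binom{t+i}{i} \le 2^N$.
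\end{proof}

\begin{proof}[Proof of Proposition \ref{BettiProp}]
Let $r = \dim \Pi \le N$. The map $\varpi$ is a finite, flat, local complete intersection morphism, so $\varpi^{-1}(\Pi)$ is a local complete intersection. We use two results from \cite[\S\S 1--2]{Ill2003}. On a local complete intersection of dimension $r$, the complex $\Ql[r]$ is perverse. For a flat family of such schemes over a trait, its nearby and vanishing cycles are perverse, so $\Ql[r]$ on the special fibre is a perverse subsheaf of the nearby cycles.

In particular, $K = \cF_\pi|_\Pi[r]$ is perverse. Fix an effective divisor $E$ of degree $2g$. Put $N' = N + 2g$, and let $\pi'$ be the representation of $\fS_{N'}$ induced from $\pi \boxtimes 1$, so that $\dim \pi' \le 2^{N'} \dim \pi$. Identify $\Pi$ with $\Pi + E \subset \Sym^{N'}$. There is a natural surjection of sheaves $\cF_{\pi'}|_{\Pi+E} \to \cF_\pi|_\Pi$. Its kernel, shifted by $r$, lies in $\pD{0}$. Thus $K$ is a perverse quotient of $\cF_{\pi'}|_{\Pi+E}[r]$.

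Lift $C$ to the ring $W$ of Witt vectors of $\overline\F_q$. The scheme of $r$-planes in the fibres of $\Sym^{N'} \to \Pic^{N'}$ is smooth over $W$, so the lifts of $\Pi + E$ are Zariski dense in its generic fibre. Choose a general lift. Let $K_\eta$ be the restriction of $\cF_{\pi'}[r]$ to its generic fibre, and let $\Psi$ be the nearby cycles of $K_\eta$. By the above, $K$ is a subquotient of $\Psi$.

We claim that $b(\Psi) \le b(K_\eta)$. Let $\mathcal O$ be the strict henselisation of the Grassmannian of $i$-planes in $\PP^r_W$ at the generic point of its special fibre. By smooth and proper base change, $H^*(L_i, \Psi)$ is the Galois cohomology of the field $\mathcal O \otimes_W \overline{\operatorname{Frac} W}$ with coefficients in the cohomology of $K_\eta$ on a generic $i$-plane. This field has no non-trivial tame extension, so its absolute Galois group is pro-$p$. The Galois cohomology is therefore just the space of invariants, which proves the claim.

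Lemmas \ref{subquotient} and \ref{charzero} now give
\[
b(K) \le 16^{r+1} x(\Psi) \le 16^{r+1} b(K_\eta) \le 64^{r+1} x(K_\eta) \le 64^{r+1} \, 2^{3N'+3g+2} \dim \pi,
\]
which is at most $2^{9(N+g+1)} \dim \pi$.
\end{proof}

\section{Proof of Theorem \ref{long}}\label{longsec}

Let $\Pi \subset \Sym^N$ be the linear system of $V_d$, and let $r = \dim \Pi$. The variety
\[
Z = \Bigl\{ (A_1, \ldots, A_k) \in \prod_i \Sym^{a_i} : A_1 + \cdots + A_k \in \Pi \Bigr\}
\]
is finite over $\Pi$. On $\Sym^{a_i}$ take the constant sheaf if $f_i = 1_{a_i}$, and the sign sheaf $\cF_{\mathrm{sgn}}$ if $f_i = \mu_{a_i}$. The latter has trace function $(-1)^{a_i} \mu$. Let $\cS$ be the restriction to $Z$ of the external product of these sheaves. Its direct image on $\Pi$ is $\cF_\pi$ for an induced representation $\pi$ of dimension at most $k^N$. The trace formula and Proposition \ref{BettiProp} give
\begin{equation}\label{trace}
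\#\Pi(\F_q) \langle f \rangle = \pm \tr(\Frob \mid H^*(Z, \cS)), \qquad \sum_i \dim H^i(Z, \cS) \le 2^{9(N+g+1)} k^N.
\end{equation}

Let $\Bbbk$ be an algebraic closure of the function field of $C^j$, and let $\Xi = x_1 + \cdots + x_j$ be the generic divisor. We work over $\Bbbk$. Let $\varphi \colon Z \to \Sym^{a_1}$ be the first projection. For $x \in \Xi$, let $\cR_x$ be the derived direct image of $\Ql$ from the complement of the divisor $\{A \ge x\} \subset \Sym^{a_1}$. These divisors cross normally. Hence $\cR = \bigotimes_x \cR_x$ is the derived direct image from the complement of their union, and
\begin{equation}\label{HR}
\cH^t \cR \cong \bigoplus_{T \le \Xi,\ \deg T = t} \Ql(-t)_{\{A \ge T\}}.
\end{equation}
Put $\kappa = \lfloor cj/12 \rfloor$.

\begin{prop}\label{vanishing}
Suppose that $f_1$ is long.
\begin{enumerate}[(i)]
\item If $f_1 = \mu_{a_1}$, then $H^i(Z, \cS) = 0$ for $i > 2r - \kappa$.
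\item If $f_1 = 1_{a_1}$, then $H^i(Z, \cS \otimes \varphi^* \cR) = 0$ for $i > 2r - j - \kappa$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{long} assuming Proposition \ref{vanishing}]
By \eqref{trace}, the part of $H^*(Z, \cS)$ of weight at most $2r - \kappa$ contributes at most $2^{9(N+g+1)} k^N q^{-\kappa/2}$ to $|\langle f \rangle|$. Since $g \le MN$ and $\kappa \gg_M N/k$, this is $O(2^{-N})$ for $q \ge q_1(M,k)$. By Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{Del1980}, the group $H^i(Z, \cS)$ has weights at most $i$. Part (i) follows.

For (ii), let $\Xi$ vary over a dense open subset $U \subset \Sym^j$ defined over $\F_q$ and consisting of reduced divisors. The complex $\cR$ is defined over $U$, and \eqref{HR} remains true once each summand is twisted by the sign character of the permutations of $T$. Write $Z_T = \varphi^{-1}\{A \ge T\}$. After shrinking $U$, we have the following identity of alternating sums in the Grothendieck group of mixed lisse sheaves on $U$:
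\begin{equation}\label{Groth}
H^*(Z, \cS \otimes \varphi^* \cR) = \sum_{t=0}^j (-1)^t \bigoplus_{\deg T = t} H^*(Z_T, \cS)(-t) \otimes \mathrm{sgn}_T.
\end{equation}
By \eqref{HR} and Deligne's theorem, $H^i(Z, \cS \otimes \varphi^* \cR)$ has weights at most $i + j$. By the proposition, the left side of \eqref{Groth} therefore has weights at most $2r - \kappa$. Use the superscript $>$ for the part of weight greater than $2r - \kappa$.

As $C^j$ is geometrically irreducible, there is an element $\gamma \in \pi_1(U)$ that maps to Frobenius and permutes the points of $\Xi$ in a single cycle. It fixes no $T$ with $0 < \deg T < j$, so those terms of \eqref{Groth} have trace zero in each weight. The two remaining terms give
\begin{equation}\label{switch}
\tr(\Frob \mid H^*(Z, \cS)^{>}) = \tr(\gamma \mid H^*(Z_\Xi, \cS)(-j)^{>}).
\end{equation}
Now $Z_\Xi$ parametrises tuples of degrees $(a_1 - j, a_2, \ldots, a_k)$ whose sum lies in $\Pi$ after $\Xi$ is added, and $\cS$ does not involve the first two entries. Apply the same argument to the second factor of $1_{a_1-j} * 1_{a_2+j} * f_3 * \cdots * f_k$, with the same $U$ and $\gamma$. The right side of \eqref{switch} is unchanged, as is the sign in \eqref{trace}. This proves (ii).
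\end{proof}

It remains to prove Proposition \ref{vanishing}, for which we need two lemmas. Let $F \in V_d(-2\Xi)$ be non-zero. Let $\Sigma(F)$ be the part of $\dv F$ supported at the points outside $\Xi$ of multiplicity at least $2$ and at the points of $\Xi$ of multiplicity at least $3$.

\begin{lemma}\label{codim}
The divisor $2\Xi$ imposes independent conditions on $V_e$ for $e \ge \lfloor d/2 \rfloor$. The divisors $\dv F \ge 2\Xi$ with $\deg \Sigma(F) \ge j/2$ form a subset of $\Pi$ of dimension at most $r - 2j - \kappa$.
\end{lemma}

\begin{proof}
Put $e_0 = \lceil d/10 \rceil$. Suppose that a reduced divisor $S$ lies over the smooth locus of $C_0$ and imposes independent conditions on $V_{e_0}$. Then $2S$ imposes independent conditions on $V_e$ for $e > 2e_0$. Indeed, for $y \in S$, choose a form vanishing on $S - y$ but not at $y$, square it, and multiply by arbitrary forms. Since $\Xi$ is generic and $j + \kappa < cN \le \dim V_{e_0}$, this applies to $S = \Xi$.

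Given $F$, choose a maximal set $T$ of points of $\Sigma(F)$, lying outside $\Xi$ and over the smooth locus, such that $\Xi + T$ imposes independent conditions on $V_{e_0}$. If $\#T \ge \kappa$, we may shrink $T$ to have size $\kappa$. Then $F$ vanishes on $2\Xi + 2T$, so such divisors form a family of dimension at most $r - 2j - 2\kappa + \kappa$.

Suppose instead that $\#T < \kappa$. By maximality, $\Sigma(F)$ is supported on the base locus of $V_{e_0}(-\Xi-T) \ne 0$ and the preimage of the singular locus. So $T$ determines $\Sigma(F)$ up to finitely many choices. Let $\Sigma'$ be obtained from $\Sigma(F)$ by lowering by $2$ each non-zero multiplicity at a point of $\Xi$. Then $\deg \Sigma' \ge j/6$, and $F$ vanishes on $2\Xi + \Sigma'$.

As $\Xi$ is cut out by forms of degree $e_0 + 1$, some $Q \in V_{e_0+1}$ has simple zeros along $\Xi$ and no other zeros on $\Sigma'$. The subspace $Q^2 V_{d-2e_0-2}$ shows that $V_d(-2\Xi - \Sigma')$ has codimension at least $h_{\Sigma'}(d - 2e_0 - 2)$ in $V_d(-2\Xi)$. By Lemma \ref{rank}, this is at least $cj/6 \ge 2\kappa$. Letting $T$ vary adds less than $\kappa$ to the dimension.
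\end{proof}

\begin{lemma}\label{costalk}
Let $x_1, \ldots, x_t$ be distinct points of $\Xi$, and let $(\Sigma_b)_{b \in S}$ be a family of effective divisors of degree $v < t$ over a variety $S$. Let
\[
E \subset V_d \times S \times (\Sym^2)^t
\]
be the set of $(F, b, Q_1, \ldots, Q_t)$ such that $F$ vanishes on $\Sigma_b$ and on each $Q_i$. Let $\cG$ be a constructible complex on $S$, and let $\cG_i$ be a constructible complex on $\Sym^2$ whose costalk at $2x_i$ is zero. Then the pullback of $\cG \boxtimes \cG_1 \boxtimes \cdots \boxtimes \cG_t$ to $E$ has zero $!$-restriction to the locus where $Q_i = 2x_i$ for all $i$.
\end{lemma}

\begin{proof}
Let $e = \lfloor d/2 \rfloor$. Choose a $t$-dimensional subspace $W \subset V_e$ on which evaluation at $x_1, \ldots, x_t$ is injective. Since $v < t$, the variety
\[
S' = \{ (b, [G]) \in S \times \PP(W) : G \text{ vanishes on } \Sigma_b \}
\]
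is proper and surjective over $S$. Proper direct image commutes with $!$-restriction. So, by cohomological descent \cite[Expos\'e V$^{\mathrm{bis}}$]{SGA4}, it suffices to prove the lemma with $S$ replaced by each fibre power of $S'$ over $S$. The assertion is also local on $S$. After relabelling, we may therefore assume that there is a morphism $b \mapsto G_b \in W$ such that $G_b$ vanishes on $\Sigma_b$ and $G_b(x_1) \ne 0$.

By Lemma \ref{codim}, for $Q_2, \ldots, Q_t$ near $2x_2, \ldots, 2x_t$ we can choose $H_1, H_2 \in V_{d-e}$ that depend regularly on these divisors, vanish on them, and restrict to a basis on $2x_1$. For $Q_1$ near $2x_1$, the forms $G_b H_1$ and $G_b H_2$ then restrict to a basis on $Q_1$.

Let $E_1 \subset E$ be the locus $Q_1 = 2x_1$. Given a point of $E_1$ and such a $Q_1$, there are unique scalars $s_1, s_2$ for which $F + G_b(s_1 H_1 + s_2 H_2)$ vanishes on $Q_1$. This form still vanishes on $\Sigma_b$ and on $Q_2, \ldots, Q_t$. We obtain an isomorphism between a neighbourhood of $E_1 \times \{2x_1\}$ in $E_1 \times \Sym^2$ and a neighbourhood of $E_1$ in $E$, preserving $b$ and all the $Q_i$. Under it, our complex is the external product of a complex on $E_1$ with $\cG_1$. By the K\"unneth formula, its $!$-restriction to $E_1$ is already zero.
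\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
Let $\cK = \cS$ in case (i), and $\cK = \cS \otimes \varphi^* \cR$ in case (ii). We use three facts about a complex in $\pD{w}$; see \cite[\S\S 4.1--4.2]{BBD}. On an affine variety it has no cohomology above degree $w$. Its $!$-restriction to a hypersurface locally defined by one equation lies in $\pD{w+1}$. If its support has dimension at most $m$, then it has no cohomology above degree $w + m$. Put
\[
Y = \varphi^{-1}\{A \ge 2\Xi\},
\]
and let $\cK^!$ be the $!$-restriction of $\cK$ to $Y$.

\emph{Step 1: the map $H^i(Y, \cK^!) \to H^i(Z, \cK)$ is surjective for $i \ge 2r - 2j$.}
If the fibre of $\varphi$ over $A$ is non-empty, then it has dimension $r - h_A(d)$, and $h_A(d) \ge ca_1 \ge 5j$ by Lemma \ref{rank}. For $h \le r$, the divisors $A$ with $h_A(d) \le h$ form a set of dimension at most $h$. Indeed, such an $A$ is supported on the finite base locus of $V_d(-A_0)$, for some $A_0 \le A$ of degree at most $h$.

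The stalk of $R^i \varphi_* \cK$ at $A$ vanishes unless $i \le 2(r - h_A(d)) + j$. So this sheaf is zero for $i > 2r - 9j$, and its support has dimension at most $(2r + j - i)/2$. It follows that $R\varphi_* \cK \in \pD{2r-4j}$.

Pass from $\Sym^{a_1}$ to $\{A \ge 2\Xi\}$ in $2j$ steps, imposing one point at a time. After $t$ steps, the $!$-restriction of $R\varphi_* \cK$ lies in $\pD{2r-4j+t}$. The next step removes an open set isomorphic to $\Sym^{a_1-t}(C \setminus \{x\})$, which is affine. As $t < 2j$, this open set has no cohomology in degrees $i \ge 2r - 2j$. The localisation sequences and base change give the claim.

\emph{Step 2: $\cK^!$ lies in $\pD{r+2j}$ in case (i), and in $\pD{r+j}$ in case (ii).}
We have $\dim Z_T = r - \deg T$ for $T \le \Xi$. By \eqref{HR}, it follows that $\cK \in \pD{r}$ in both cases. This settles case (i). In case (ii), the $!$-restriction of $\cK$ to $Z_\Xi$ lies in $\pD{r+j}$, so it suffices to show that this restriction is supported on $Y$.

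Let $z \in Z_\Xi \setminus Y$, so that some $x \in \Xi$ has multiplicity exactly one in $A_1$. The variety $Z' = \{(z', y) \in Z \times C : y \le \varphi(z')\}$ is \'etale over $Z$ at $(z,x)$. Let $\xi \colon Z' \to C$ be the projection, and write $\cK = \cK' \otimes \varphi^* \cR_x$. The complex $\cK'$ is defined over the algebraic closure of the field generated by the other points of $\Xi$, and $x$ is generic over that field. By Deligne's theorem on generic local acyclicity \cite[Th.\ finitude, 2.13]{SGA4half}, the pullback of $\cK'$ to $Z'$ is universally locally acyclic for $\xi$ over a neighbourhood of $x$.

Near $(z,x)$, the pullback of $\cR_x$ is $\xi^* R\iota_* \Ql$, where $\iota$ is the inclusion of $C \setminus \{x\}$ in $C$. By local acyclicity \cite[Th.\ finitude, Appendice, 2.10]{SGA4half}, the pullback of $\cK$ is thus the derived direct image of its restriction to the complement of $\xi^{-1}(x)$. Its $!$-restriction to $\xi^{-1}(x)$ therefore vanishes there, as required.

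\emph{Step 3: the support of $\cK^!$ has dimension at most $r - 2j - \kappa$.}
By Lemma \ref{codim}, it suffices to show that $\cK^!$ vanishes at each point $z \in Y$ whose form $F$ has $v = \deg \Sigma(F) < j/2$. Label the points of $\Xi$ outside $\Sigma(F)$ as $x_1, \ldots, x_t$, and note that $t \ge j - v/3 > v$. At $z$ we can write
\[
A_1 = \Sigma_1 + Q_1 + \cdots + Q_t + R_1, \qquad A_i = \Sigma_i + R_i \quad (i \ge 2),
\]
where $Q_i = 2x_i$, the $\Sigma_i$ sum to $\Sigma(F)$, and $\sum R_i$ is reduced and disjoint from the other summands.

Addition of divisors with disjoint supports is \'etale, so this decomposition extends to an \'etale neighbourhood of $z$. For the same reason, forgetting how $\sum R_i$ is split into the $R_i$ is \'etale. Pass to the $\mathbb G_m$-torsor over $Z$ given by the choice of $F$, which is harmless because it is smooth. Near $z$, this torsor is \'etale locally isomorphic to the variety $E$ of Lemma \ref{costalk}, with $S = \prod_i \Sym^{\deg \Sigma_i}$.

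The sign sheaf is multiplicative on disjoint sums, and it is \'etale locally constant on reduced divisors. So $\cK$ corresponds locally to a complex $\cG \boxtimes \cG_1 \boxtimes \cdots \boxtimes \cG_t$. In case (i), $\cG_i$ is the sign sheaf on $\Sym^2$. Its costalk at $2x_i$ is the anti-invariant part of the costalk of $\Ql$ on the smooth surface $C^2$, which is zero. In case (ii), $\cG_i$ is a derived direct image from the complement of $\{Q \ge x_i\}$, so its costalk at $2x_i$ is again zero. Locally, $Y$ lies in the locus where $Q_i = 2x_i$ for all $i$. Lemma \ref{costalk} now shows that $\cK^!$ vanishes at $z$.

By Steps 2 and 3, the group $H^i(Y, \cK^!)$ vanishes for $i > 2r - \kappa$ in case (i), and for $i > 2r - j - \kappa$ in case (ii). As $\kappa < j$, Step 1 completes the proof.
\end{proof}

\end{document}
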